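# Singularities survive finite pull-back: the Ebenfelt–Rothschild problem and totally invariant subvarieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the pull-back problem of Ebenfelt and Rothschild in every codimension: if the reduced preimage of an analytic germ under a finite map $(\mathbb C^n,0)\to(\mathbb C^n,0)$ is smooth, then the germ is smooth. We then prove that totally invariant divisors of an int-amplified endomorphism of any projective manifold have normal crossings, and that totally invariant subvarieties of any codimension have smooth branches. As a consequence, a Fano manifold of Picard number one is a projective space if it has a non-invertible surjective endomorphism with a totally invariant divisor. For hypersurfaces, we also prove a topological pull-back theorem by the acyclicity argument of Zhong and Wang.

## 1. Results

We work over $\mathbb C$. Analytic sets and their preimages carry the reduced structure.

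Let $(V,x)$ be a germ of pure dimension $d\ge1$ in a manifold $X$. We say that it has **independent branches** if its irreducible components $V_i$ are smooth and the lines $\bigwedge^dT_xV_i\subset\bigwedge^dT_xX$ are linearly independent. For an irreducible germ this means smoothness. For a hypersurface it means normal crossings.

### The pull-back problem

Let $F:(\mathbb C^n,0)\to(\mathbb C^n,0)$ be finite and holomorphic. Ebenfelt and Rothschild [ER] asked whether an analytic germ $V$ must be smooth when $F^{-1}(V)$ is smooth. The known cases are:

- $V$ is a curve, or $\det DF\not\equiv0$ on $F^{-1}(V)$ [ER]; see also [De].
- $F$ has prime degree, is triangular, or is generically injective on $F^{-1}(V)$ (Lebl [Le]).
- $V$ is a hypersurface (Giraldo–Roeder [GR]; another proof is in [FHP]).
- $V$ is a geometric complete intersection (Nowak [No]).

In general $V$ was known to be normal and prefactorial (Lipman and Lebl; see [Le]).

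**Theorem A.** *Let $F:(\mathbb C^n,0)\to(\mathbb C^n,0)$ be a finite holomorphic germ and $V$ an analytic germ. If $F^{-1}(V)$ is smooth, then $V$ is smooth. More generally, if $F^{-1}(V)$ has independent branches, then so does $V$.*

### Totally invariant subvarieties

A surjective endomorphism $f$ of a projective variety is *int-amplified* if $f^*H-H$ is ample for some ample divisor $H$. This includes *polarized* endomorphisms, for which $f^*H\sim qH$ with $q>1$. A subset $V$ is *totally invariant* if $f^{-1}(V)=V$.

On $\mathbb P^n$, irreducible totally invariant subvarieties were recently shown to be linear [LM], and even simultaneously coordinate subspaces [MY]. On an arbitrary projective manifold, the best result I know is due to Broustet and Höring and concerns a divisor $D$ and a polarized $f$. They prove that $(X,D)$ is log canonical [BH14] and that $\operatorname{Sing}D$ has pure codimension one in $D$ [BH26]. Thus $D$ has normal crossings at a *general* point of each component of $\operatorname{Sing}D$. We treat every point and every codimension.

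**Theorem B.** *Let $f$ be an int-amplified endomorphism of a projective manifold $X$. Let $V\subset X$ be a totally invariant Zariski closed subset of pure dimension $d\geq 1$. Then $V$ has independent branches at every point. In particular:*

1. *every totally invariant divisor has normal crossings;*
2. *the normalization of $V$ is smooth and is immersed in $X$.*

A long-standing conjecture says that $\mathbb P^n$ is the only Fano manifold of Picard number one with a non-invertible surjective endomorphism; see [KT] for known cases. Hwang and Nakayama [HN] proved it when the endomorphism is étale outside a totally invariant divisor. We remove the étaleness hypothesis.

**Theorem C.** *Let $f$ be a surjective endomorphism of degree $>1$ of a projective manifold $X$. If $D$ is a totally invariant ample prime divisor, then $X\cong\mathbb P^n$ and $D$ is a hyperplane. In particular, the conjecture holds whenever the endomorphism has a nonzero totally invariant divisor.*

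We do not address the conjecture when there is no such divisor.

### Method

Zhong and Wang [ZW] prove a Lewy theorem for pluriharmonic maps by the following idea. A map transports the homology of a smooth model to an unknown hypersurface germ. Duality then makes a Milnor fibre acyclic. Its monodromy therefore has Lefschetz number $1$, which by A'Campo's theorem forces multiplicity one.

In §2 we apply this argument to maps of nonzero degree in place of homeomorphisms. It solves the pull-back problem for hypersurfaces even when $F$ is only continuous.

In higher codimension that topological statement is false. In §3 we work with square-integrable holomorphic forms and with the exceptional fibre of a resolution. Acyclicity and duality again show that an Euler characteristic equals $1$, and a second computation shows that it equals the multiplicity. Theorems A–C rest on the argument of §3.

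The sheaf $\mathcal Q$ below and the injectivity of pull-back on it also appear in [MY]. There it is shown, on the way to linearity in $\mathbb P^n$, that $\mathcal Q$ vanishes in codimension one. Our main new steps are the smoothness criterion (Theorem 3.2) and the proof that $\mathcal Q$ vanishes everywhere (§5).

## 2. Hypersurfaces: the Milnor fibre argument

**Theorem 2.1.** *Let $V\subset(\mathbb C^n,0)$, $n\ge2$, be a hypersurface germ. Let $F:(\mathbb R^{2n},0)\to(\mathbb C^n,0)$ be continuous, with $F^{-1}(0)=\{0\}$ and nonzero local degree. If $F^{-1}(V)=\mathbb R^{2n-2}$ as germs, then $V$ is smooth.*

*Proof.* Let $g$ be a reduced equation of $V$, and let $B$ be a Milnor ball with boundary $S$. Put $U=S\setminus V$. The Milnor fibration $g/|g|:U\to S^1$ has connected fibre $P$, because $g$ is reduced. Its monodromy $h$ is quasi-unipotent on $H_*(P;\mathbb Q)$ (see [Mi, Di]). Choose $N\ge1$ with $h_*^N$ unipotent.

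The conical structure gives a retraction $r:B\setminus0\to S$ with $r^{-1}(V\cap S)=(V\cap B)\setminus0$. On a small sphere $S'$ in the source, $r\circ F$ has nonzero degree. It restricts to a proper map of the same degree
$$U':=S'\setminus\mathbb R^{2n-2}\longrightarrow U,$$
and $U'$ is homotopy equivalent to a circle.

Let $U_N\to U$ be the $N$-fold cyclic cover, which fibres over $S^1$ with fibre $P$ and monodromy $h^N$. Some component of $U'\times_UU_N$ maps properly to $U_N$ with nonzero degree. By Poincaré duality this map is onto in rational homology. The component is a homotopy circle, so $b_1(U_N)\le1$ and $b_j(U_N)=0$ for $j\ge2$.

The Wang sequence
$$0\to\operatorname{coker}\big(h_*^N-1\mid H_j(P)\big)\to H_j(U_N)\to\ker\big(h_*^N-1\mid H_{j-1}(P)\big)\to0$$
now shows that $h_*^N-1$ is onto on $H_j(P;\mathbb Q)$ for $j\ge1$. It is also nilpotent. Hence $P$ is rationally acyclic, and $h$ has Lefschetz number $1$. By A'Campo's theorem [A], this number is $0$ if $dg(0)=0$. So $V$ is smooth. ∎

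Theorem 2.1 fails in higher codimension. The link of any irreducible curve germ $V\subset\mathbb C^3$ is an unknotted circle in $S^5$, so the germ of $(\mathbb C^3,V)$ is homeomorphic to that of $(\mathbb C^3,\mathbb C)$.

## 3. A smoothness criterion in every codimension

Let $V$ be an analytic set of pure dimension $d\ge1$ in a manifold $X$, and let $\pi:V'\to V$ be a resolution. The Grauert–Riemenschneider sheaf $\mathcal G_V=\pi_*\omega_{V'}$ consists of the holomorphic $d$-forms $\eta$ on $V_{\rm reg}$ such that $|\eta|^2:=i^{d^2}\eta\wedge\bar\eta$ is integrable near every point of $V$. Its stalk is the direct sum of the corresponding stalks of the branches. Put
$$\mathcal Q_V=\operatorname{coker}\big(\Omega^d_X\to\mathcal G_V\big).$$
This coherent sheaf is supported in $\operatorname{Sing}V$. All stalks below are analytic stalks.

Fix $x\in V$, with maximal ideal $\mathfrak m$, and coordinates $z=(z_1,\dots,z_n)$ on $X$ centred at $x$. After shrinking $V$, choose $\pi$ projective with $\mathfrak m\mathcal O_{V'}=\mathcal O(-M)$, where $E=M_{\rm red}$ has simple normal crossings. For a divisor $\Delta$ supported on $E$, write
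$$G(\Delta)=(\pi_*\omega_{V'}(\Delta))_x,\qquad G=G(0)=\mathcal G_{V,x}.$$

We use relative Kawamata–Viehweg vanishing (see [Na] for analytic spaces). It says that $R^i\pi_*\omega_{V'}(\lceil\Delta\rceil)=0$ for $i>0$ if $\Delta$ is a $\pi$-nef $\mathbb Q$-divisor with simple normal crossing support. The divisor $-M$ is $\pi$-nef, and $E-kM=\lceil-(k-\varepsilon)M\rceil$ for small $\varepsilon>0$. So for $i>0$,
$$R^i\pi_*\omega_{V'}(-kM)=0\quad(k\ge0),\qquad R^i\pi_*\omega_{V'}(E-kM)=0\quad(k\ge1).\tag{1}$$

Put $L=\mathcal O(-M)$. Since $\dim E=d-1$, any $d$ general linear forms $t_1,\dots,t_d$ in $z$ generate $L$ near $E$. They give an exact Koszul complex of vector bundles near $E$:
$$0\to\mathcal O\to L^{\oplus d}\to\cdots\to(L^{d-1})^{\oplus d}\to L^d\to0.\tag{2}$$

**Lemma 3.1.**

(a) *The image of $\Omega^d_{X,x}$ in $G$ lies in $G(E-dM)$.*

(b) *If $\eta\in G$ and $|z|^{-2d}|\eta|^2$ is integrable near $x$, then $\eta\in\mathfrak mG$.*

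*Proof.* (a) Locally on $V'$ write $\pi^*z_j=\mu w_j$, where $\mu$ is a monomial equation of $M$. Then
$$\pi^*dz_j=\mu\,(dw_j+w_j\,d\mu/\mu)\in\mu\,\Omega^1_{V'}(\log E).$$
A product of $d$ such forms lies in $\mu^d\omega_{V'}(E)$.

(b) This is Skoda's theorem, proved as in [La, §9.6]. The meromorphic form $\mu^{-d}\pi^*\eta$ is square-integrable, hence holomorphic. So $\eta\in G(-dM)$. Tensor (2) with $\omega_{V'}$. By (1), the complex remains exact after applying $\pi_*$. Therefore
$$G(-dM)=(t_1,\dots,t_d)\,G(-(d-1)M)\subset\mathfrak mG.\qquad∎$$

**Theorem 3.2.** *We have $\mathcal Q_{V,x}=0$ if and only if $(V,x)$ has independent branches.*

*Proof.* Suppose first that $(V,x)$ is irreducible and $\mathcal Q_{V,x}=0$. We show that its multiplicity $e$ equals $1$. By Lemma 3.1(a),
$$G(\Delta)=G\quad\text{whenever}\quad E-dM\le\Delta\le0.\tag{3}$$

*Acyclicity.* Let $T$ be either of the projective schemes $E$ and $M$. For $k\ge1$, adjunction gives
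$$0\to\omega_{V'}(-kM)\to\omega_{V'}(T-kM)\to\omega_T\otimes L^k\to0.$$
By (1), the sheaf $\omega_T\otimes L^k$ has no higher cohomology, and its space of sections is $G(T-kM)/G(-kM)$. By (3), for both choices of $T$,
$$H^*(T,\omega_T\otimes L^k)=0\quad(1\le k\le d-1),\tag{4}$$
$$\chi(T,\omega_T\otimes L^d)=h^0(T,\omega_T\otimes L^d)=\dim G/G(-dM).\tag{5}$$

*The number (5) equals $1$.* Take $T=E$. Tensor (2) with the line bundle $\omega_E$ on $E$. By (4) all the middle terms are acyclic. With Serre duality this gives
$$H^0(E,\omega_E\otimes L^d)\cong H^{d-1}(E,\omega_E)\cong H^0(E,\mathcal O_E)^*.$$
The scheme $E$ is reduced. It is connected because $(V,x)$ is irreducible. So this space has dimension $1$.

*The number (5) equals $e$.* Take $T=M$. The cycle $M$ pushes forward to the cycle of the projectivized tangent cone, so $(L^{d-1}\cdot M)=e$. Thus $\chi(M,\omega_M\otimes L^k)$ is a polynomial in $k$ with leading term $e\,k^{d-1}/(d-1)!$. By (4) it vanishes at $1,\dots,d-1$. It therefore equals $e\binom{k-1}{d-1}$, and its value at $k=d$ is $e$.

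Hence $e=1$. A reduced pure-dimensional germ of multiplicity one is smooth [Ch, §11].

Now let $(V,x)$ have branches $V_1,\dots,V_r$. If $\mathcal Q_{V,x}=0$, then $\mathcal Q_{V_i,x}=0$ for each $i$, so each $V_i$ is smooth. When all the $V_i$ are smooth,
$$G/\mathfrak mG=\bigoplus_i\textstyle\bigwedge^dT_x^*V_i.$$
By Nakayama's lemma, $\mathcal Q_{V,x}=0$ then holds exactly when $\bigwedge^dT_x^*X$ maps onto this sum. By duality, this says that the lines $\bigwedge^dT_xV_i$ are independent. ∎

## 4. The pull-back problem

Let $F:U\to U'$ be a finite map of degree $\delta$ between connected $n$-dimensional complex manifolds. Let $\alpha$ be a holomorphic $p$-form on $U$. Off the branch locus, define $\operatorname{Tr}\alpha$ as the sum of the pull-backs of $\alpha$ by the $\delta$ local inverses of $F$.

It is classical that $\operatorname{Tr}\alpha$ extends holomorphically to $U'$. Over a general point of the branch divisor this is a computation for the maps $(z_1^k,z_2,\dots,z_n)$, and Hartogs' theorem handles the remaining points.

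Let $V\subset U'$ have pure dimension $d$, and put $W=F^{-1}(V)$. Since $F$ is finite and flat, $W$ also has pure dimension $d$.

**Lemma 4.1.** *Let $\eta$ be a holomorphic $p$-form on $V_{\rm reg}$. If $\alpha$ restricts to $F^*\eta$ on $W_{\rm reg}\cap F^{-1}(V_{\rm reg})$, then $\operatorname{Tr}\alpha$ restricts to $\delta\eta$ on $V_{\rm reg}$.*

Here $V$ is allowed to lie inside the branch locus.

*Proof.* Consider the ordered $\delta$-tuples of distinct points of $U$ having a common image. Their closure in $U^\delta$ is a union of components of the $\delta$-fold fibre product of $U$ over $U'$. Let $\Sigma$ be a resolution of this closure. We obtain a proper surjection $\rho:\Sigma\to U'$ and maps $\sigma_1,\dots,\sigma_\delta:\Sigma\to U$ with $F\sigma_i=\rho$. The identity
$$\rho^*\operatorname{Tr}\alpha=\sum_i\sigma_i^*\alpha$$
holds on a dense open set, hence on all of $\Sigma$.

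Let $V_0$ be a component of $V$, and choose a component $S$ of $\rho^{-1}(V_0)$ mapping onto $V_0$. Near a general point of $S$, the map $\rho|_S$ is a submersion to $V_{\rm reg}\setminus F(\operatorname{Sing}W)$. There each $\sigma_i$ maps $S$ into $W_{\rm reg}\cap F^{-1}(V_{\rm reg})$. Hence
$$(\sigma_i|_S)^*\alpha=(\sigma_i|_S)^*F^*\eta=(\rho|_S)^*\eta.$$
Summing over $i$ gives $(\rho|_S)^*(\operatorname{Tr}\alpha-\delta\eta)=0$. So the claimed equality holds on a nonempty open subset of $V_0\cap V_{\rm reg}$. This manifold is connected, so it holds throughout. ∎

By change of variables, pull-back by the finite map $W\to V$ preserves square-integrability. Square-integrable holomorphic top forms extend across analytic subsets of a manifold. So $F^*$ maps $\mathcal G_V$ to $\mathcal G_W$, and hence $\mathcal Q_V$ to $\mathcal Q_W$.

**Corollary 4.2.** *For every $x\in W$, the map $F^*:\mathcal Q_{V,F(x)}\to\mathcal Q_{W,x}$ is injective.*

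*Proof.* Suppose $F^*\eta=\alpha|_W$ near $x$. Apply Lemma 4.1 to a small finite representative of the germ of $F$ at $x$. It gives $\eta=\delta^{-1}(\operatorname{Tr}\alpha)|_V$. ∎

**Proof of Theorem A.** Put $W=F^{-1}(V)$. The germ $F$ is finite and surjective, so $V=F(W)$ has the same pure dimension as $W$. Dimension zero is trivial. If $W$ has independent branches, then $\mathcal Q_{W,0}=0$ by Theorem 3.2. Corollary 4.2 gives $\mathcal Q_{V,0}=0$, so $V$ has independent branches. If $W$ is smooth, then $V=F(W)$ is also irreducible, hence smooth. ∎

## 5. Totally invariant subvarieties

We need three lemmas. The first is standard, and the degree inequality in the second is known (compare [Me]).

**Lemma 5.1.** *Let $g$ be a finite surjective endomorphism of a normal variety, and let $S$ be Zariski closed with $g^{-1}(S)\subset S$. Then $g^{-1}(S)=S$, and every component of $S$ is totally invariant under some iterate of $g$.*

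*Proof.* The decreasing chain $g^{-k}(S)$ stabilizes. Applying the surjective map $g^k$ for large $k$ gives $g^{-1}(S)=S$. By going-down and finiteness, a point is the generic point of a component of $S$ if and only if its image is. So $g$ permutes these finitely many points, and an iterate fixes them. By going-down, every component of the preimage of a component $S_i$ dominates $S_i$. For this iterate, the preimage of $S_i$ is therefore $S_i$. ∎

**Lemma 5.2.** *Let $g$ be an int-amplified endomorphism of a normal projective variety $Y$. Let $Z\subsetneq Y$ be closed, irreducible and totally invariant. Then for every $y\in Z$, the map $g^*:\mathcal O_{Y,g(y)}\to\mathcal O_{Y,y}/\mathfrak m_y^2$ is not surjective.*

*Proof.* Let $s=\dim Z$ and $r=\operatorname{codim}Z>0$. Choose $H$ ample and $\lambda>1$ with $g^*H-\lambda H$ nef. Put $H_k=(g^k)^*H$, so that $H_k-\lambda^kH$ is nef. For large $m$, the variety $Z$ is a component of a proper intersection of $r$ members of $|mH|$. Hence
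$$(\deg g|_Z)^k(H^s\cdot Z)=(H_k^s\cdot Z)\le m^r(H_k^s\cdot H^r)\le m^r\lambda^{-kr}(\deg g)^k(H^{s+r}).$$
Letting $k\to\infty$ gives $\deg g|_Z<\deg g$.

Suppose the map is surjective at some $y\in Z$. Then $g$ is a local embedding at $y$, and so at all points of a dense Zariski open subset of $Z$. The germs of $Y$ are irreducible of equal dimension, so $g$ is a local isomorphism at those points. By total invariance, the fibre of $g$ over a general point of $Z$ consists of $\deg g|_Z$ such points. This forces $\deg g=\deg g|_Z$, a contradiction. ∎

**Lemma 5.3.** *Let $Y$ be a normal algebraic variety. There is an integer $c\ge2$ with the following property. For all $y\in Y$, all $h\in\mathcal O_{Y,y}\setminus\mathfrak m_y^2$ and all $\eta\in\mathcal G_{Y,y}$, the density $|h|^{-2/c}|\eta|^2$ is integrable near $y$.*

*Proof.* Let $\pi:Y'\to Y$ be a resolution, so that $\mathcal G_Y=\pi_*\omega_{Y'}$. For $c\ge2$ put
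$$T_c=\{p\in Y':\ \pi^*h\in\mathfrak m_p^c\text{ for some }h\in\mathcal O_{Y,\pi(p)}\setminus\mathfrak m_{\pi(p)}^2\}.$$
Membership in $T_c$ is a rank condition on the linear maps from $\mathcal O_{\pi(p)}/\mathfrak m_{\pi(p)}^c$ to $\mathcal O_p/\mathfrak m_p^c$ and to $\mathcal O_{\pi(p)}/\mathfrak m_{\pi(p)}^2$. These maps are the fibres of morphisms between coherent sheaves of principal parts. So the $T_c$ form a decreasing sequence of constructible sets.

Fix $p\in Y'$ and put $y=\pi(p)$. We claim that $\widehat{\mathcal O}_y\to\widehat{\mathcal O}_p$ is injective. The source is a domain, finite over $\mathbb C[[t]]$ for a system of parameters $t$ of $\mathcal O_y$. A nonzero kernel would contain a nonzero element of $\mathbb C[[t]]$; take one of least order. The Jacobian of $\pi^*t$ is not identically zero. By the chain rule, the partial derivatives of this element also lie in the kernel. This contradicts minimality and proves the claim.

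Chevalley's lemma says that in a complete Noetherian local ring, a decreasing sequence of ideals with zero intersection eventually lies in any given power of the maximal ideal. Applied to the preimages of the ideals $\mathfrak m_p^c$, it gives $p\notin T_c$ for large $c$. Thus $\bigcap_cT_c=\emptyset$.

A decreasing sequence of nonempty constructible subsets of a complex variety has nonempty intersection: the closures stabilize, and Baire's theorem applies. So $T_c=\emptyset$ for some $c$.

For this $c$, the function $\pi^*h$ vanishes to order less than $c$ at every point of the compact fibre $\pi^{-1}(y)$. By Weierstrass preparation, $|\pi^*h|^{-2/c}$ is locally integrable at such points. Since $\pi^*\eta$ is holomorphic, the lemma follows. ∎

**Proof of Theorem B.** By Theorem 3.2 we must show that $\mathcal Q=\mathcal Q_V$ is zero. Suppose that its support $S$, a Zariski closed subset of $\operatorname{Sing}V$, is nonempty. Corollary 4.2 gives $f^{-1}(S)\subset S$.

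Let $Z$ be a component of $S$. Let $\nu:Y\to V$ be the normalization and $g:Y\to Y$ the lift of $f|_V$. By Lemma 5.1, after passing to an iterate we may assume that $Z$, all components of $V$, and all components of $\nu^{-1}(Z)$ are totally invariant. On each component of $Y$ the map $g$ is int-amplified. So Lemma 5.2 applies at every point of $\nu^{-1}(Z)$.

*Step 1. There is $x\in Z$ such that $(f^j)^*:\mathcal Q_{f^j(x)}\to\mathcal Q_x$ is bijective for all $j$.*

If $Z$ is a point, this follows from Corollary 4.2, because $\mathcal Q_x$ is finite-dimensional. Otherwise choose a smooth dense Zariski open set $Z^\circ\subset Z$ that meets no other component of $S$, and on which the sheaves $I_Z^i\mathcal Q/I_Z^{i+1}\mathcal Q$ are locally free over $\mathcal O_Z$. Let $\ell$ be the sum of their ranks.

Let $a\in Z^\circ\cap f^{-1}(Z^\circ)$ be a point where $f|_Z$ is étale. Choose functions $t$ on $X$ near $f(a)$ that restrict to coordinates on $Z$. Near $f(a)$, the sheaf $\mathcal Q$ is free of rank $\ell$ over the holomorphic functions of $t$. Near $a$, it is free of rank $\ell$ over the holomorphic functions of $t\circ f$.

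Thus $f^*$ is given near $a$ by a holomorphic $\ell\times\ell$ matrix. By Corollary 4.2 its determinant is not identically zero. So $f^*:\mathcal Q_{f(x)}\to\mathcal Q_x$ is bijective for all $x$ outside a subset of $Z$ of measure zero. The preimages of that subset under the iterates of $f|_Z$ also have measure zero. Choose $x$ outside all of them.

Put $x_j=f^j(x)$. Let $c$ be as in Lemma 5.3 for all components of $Y$. Choose $N\ge2$ such that
$$\mathfrak m_{y_0}^N\subset\mathfrak m_x^{cd}\,\mathcal O_{Y,y_0}\qquad\text{for all }y_0\in\nu^{-1}(x).\tag{6}$$

*Step 2. There is $j$ such that, for every $y_0\in\nu^{-1}(x)$ and $y=g^j(y_0)$, some $h\in\mathcal O_{Y,y}\setminus\mathfrak m_y^2$ satisfies $h\circ g^j\in\mathfrak m_{y_0}^N$.*

Consider the finite-dimensional algebras
$$R_j=\prod_{y\in\nu^{-1}(x_j)}\mathcal O_{Y,y}/\mathfrak m_y^N$$
and the maps $g^*:R_{j+1}\to R_j$. The images of the $R_j$ in $R_0$ decrease. So for some $j$, the algebras $R_j$ and $R_{j+1}$ have the same image in $R_0$. This means
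$$R_j=g^*R_{j+1}+K,\qquad K=\ker(R_j\to R_0).$$
Project this equality to $\mathcal O_{Y,y}/\mathfrak m_y^2$. By Lemma 5.2, the first summand does not map onto it. Hence some element of $K$ has nonzero image there. Take for $h$ a lift of its $y$-component.

*Step 3. For this $j$, we have $(f^j)^*\mathcal G_{V,x_j}\subset\mathfrak m_x\mathcal G_{V,x}$.*

Let $\eta\in\mathcal G_{V,x_j}$, viewed as a form on $Y$. Take $y_0$, $y$, $h$ as in Step 2. By Lemma 5.3, $|h|^{-2/c}|\eta|^2$ is integrable near $y$. Since $g^j$ is finite,
$$|h\circ g^j|^{-2/c}\,|(g^j)^*\eta|^2$$
is integrable near $y_0$. By (6), $|h\circ g^j|\le C|z\circ\nu|^{cd}$ near $y_0$, where $z$ are coordinates centred at $x$. So $|z|^{-2d}|(f^j)^*\eta|^2$ is integrable on every branch of $V$ at $x$. Lemma 3.1(b) gives the assertion.

Steps 1 and 3 give $\mathcal Q_x=\mathfrak m_x\mathcal Q_x$. By Nakayama's lemma $\mathcal Q_x=0$, contradicting $x\in S$. ∎

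**Remark 5.4 (crossings do occur).** An irreducible totally invariant divisor need not be smooth. Let $A$ be an elliptic curve. Let $\mathbb Z/3$ act freely on $\mathbb P^2\times A$, by cyclic permutation of the coordinates and translation by a point of order $3$. The map
$$([z_0:z_1:z_2],a)\mapsto([z_0^4:z_1^4:z_2^4],-2a)$$
commutes with the action and induces an int-amplified endomorphism of the quotient. The image of $\{z_0z_1z_2=0\}\times A$ is irreducible, totally invariant and singular.

**Remark 5.5.** Theorem B contains the linearity theorem of [LM]. Extend an endomorphism $[f_0:\dots:f_n]$ of $\mathbb P^n$, of algebraic degree $q>1$, to $[f_0:\dots:f_n:t^q]$ on $\mathbb P^{n+1}$. The cone over an irreducible totally invariant subvariety is totally invariant and has one branch at its vertex. It is therefore smooth there, hence linear.

## 6. Proof of Theorem C

We use three published results.

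- **(HN)** Let $X$ be a Fano manifold of Picard number one, $f$ a surjective endomorphism of degree $>1$, and $D$ a reduced totally invariant divisor. If $f$ is étale on $X\setminus D$, then $X\cong\mathbb P^n$ and $D$ is a union of $n+1$ hyperplanes ([HN, Theorem 2.1]; see also [MZ]).
- **(AF)** Let $(Y,C)$ be a projective log canonical pair with $-(K_Y+C)$ ample, and let $W$ be a reduced union of log canonical centres. Then $H^1(Y,I_W)=0$, so $W$ is connected (Ambro [Am], Fujino [Fu]).
- **(W)** If $X$ is a projective manifold of dimension $n\ge2$, $L$ is ample and $H^0(X,T_X\otimes L^{-1})\ne0$, then $(X,L)\cong(\mathbb P^n,\mathcal O(1))$ (Wahl [Wa]).

Write $f^*D=qD$. Then $\deg f=q^n$, so $q\ge2$ and $f$ is polarized. If $n=1$, then $f$ is ramified and Riemann–Hurwitz gives $X=\mathbb P^1$. Assume $n\ge2$. By Theorem B, $D$ has normal crossings. Its normalization $\nu:\widetilde D\to D$ is smooth and connected.

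*Step 1: logarithmic Bott vanishing.* We recall the argument of Kawakami and Totaro [KT, To]. The sheaf $\mathcal K^p=\Omega_X^p(\log D)(-D)$ consists of the holomorphic $p$-forms that restrict to zero on $D_{\rm reg}$. By Lemma 4.1 with $\eta=0$, the normalized trace splits $\mathcal K^p\to f^k_*\mathcal K^p$. So for ample $A$, the group $H^i(\mathcal K^p\otimes A)$ injects into $H^i(\mathcal K^p\otimes(f^k)^*A)$. For $i>0$ and large $k$, the latter is zero by Fujita's vanishing theorem. Thus
$$H^i(X,\mathcal K^p\otimes A)=0\qquad(i>0,\ A\text{ ample}).\tag{7}$$

*Step 2: $-(K_X+D)$ is ample.* Taking $p=1$ and $A=\mathcal O(D)$ in (7) gives $H^1(\Omega^1_X(\log D))=0$. The residue sequence
$$0\to\Omega_X^1\to\Omega_X^1(\log D)\to\nu_*\mathcal O_{\widetilde D}\to0$$
then gives $h^{1,1}(X)\le1$. So $X$ has Picard number one.

The ramification formula reads $K_X+D=f^*(K_X+D)+R$, where $R\ge0$ is the part of the ramification divisor not supported on $D$. Hence $-(q-1)(K_X+D)\equiv R$, and $X$ is Fano. If $R=0$, then (HN) contradicts the irreducibility of $D$. So $R\neq0$, and $-(K_X+D)$ is ample.

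*Step 3: $D$ is smooth.* Let $k$ be the largest number of branches of $D$ at a point, and suppose $k\ge2$. Let $Z$ be a connected component of the locus where $k$ branches meet. It is a closed submanifold of codimension $k$, and $\nu^{-1}(Z)\to Z$ is étale of degree $k$.

On a finite étale cover of $Z$ that labels the branches, the normal bundle splits into $k$ line bundles whose product is the pull-back of $\mathcal O(D)$. Hence $K_Z\equiv(K_X+D)|_Z$. So $Z$ is a point or a Fano manifold, and is simply connected. Therefore $\nu^{-1}(Z)$ has $k$ connected components.

Let $C=\nu^{-1}(\operatorname{Sing}D)$. This is a normal crossing divisor on $\widetilde D$, and $-(K_{\widetilde D}+C)=-\nu^*(K_X+D)$ is ample. Each component of $\nu^{-1}(Z)$ has codimension $k-1$ in $\widetilde D$, and $C$ has multiplicity $k-1$ along it. So each is a log canonical centre of $(\widetilde D,C)$. By (AF) their union is connected, a contradiction.

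*Step 4: a vector field.* Tensor the exact sequence
$$0\to\mathcal K^{n-1}\to\Omega_X^{n-1}\to\omega_D\to0$$
with the ample bundle $A=\mathcal O(-K_X-D)$. This gives
$$0\to\mathcal K^{n-1}\otimes A\to T_X(-D)\to\mathcal O_D\to0.$$
By (7), the section $1$ of $\mathcal O_D$ lifts to $T_X(-D)$. By (W), $X\cong\mathbb P^n$ and $D$ is a hyperplane.

Finally, suppose $X$ has Picard number one and $f$ has a nonzero totally invariant divisor. Each component of this divisor is ample, and is totally invariant under an iterate by Lemma 5.1. The first assertion applies to it. ∎
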